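\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eig}[thm]{Properties}
\newtheorem{notas}[thm]{Notations}
\numberwithin{equation}{section}

\newcommand{\Spec}{{\rm Spec\,}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\Lie}{{\rm Lie\,}}
\newcommand{\Rep}{{\rm Rep}}
\newcommand{\red}{{\rm red}}
\newcommand{\et}{{\rm \acute{e}t}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Q}{{\mathbb Q}}

\begin{document}

\title[Fiber functors and points]{Fiber functors and points of curves in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

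\begin{abstract}
Esnault and Hai attach a universal covering to a fiber functor over a scheme $S$, and ask which geometric and arithmetic assumptions allow one to pass from the fiber functor to an $S$-point. We treat Nori's category of a projective curve of genus $\ge 2$ in characteristic $p$. If the curve is not isotrivial and the ground field fulfills a condition on Brauer groups, then the universal covering has exactly one section over any reduced $S$ of finite type. For function fields, for complete discretely valued fields, and for fields with $[k:k^p]\le p$, these assumptions are also necessary.
\end{abstract}
\maketitle

\section{Introduction}
\noindent
Let $X$ be a smooth projective geometrically connected curve of genus $\ge 2$ over a field $k$. A rational point of $X$ splits the projection
\begin{equation}\label{1.1}
\epsilon:\pi_1(X,\bar x)\to {\rm Gal}(k^s/k).
\end{equation}
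Grothendieck's section conjecture \cite{Gr} asserts that, for $k$ of finite type over $\Q$, each conjugacy class of splittings arises from exactly one point. Esnault and Hai give a linear form to this problem. In characteristic $0$, they identify the classes of splittings with the neutral fiber functors on the category of finite connections, which for $X$ proper is Nori's category $\sC^N(X)$ of essentially finite bundles (\cite[Corollary~4.6, Theorem~2.15]{EH}). Thus, if the conjecture holds, neutral fiber functors and rational points are the same (\cite[Theorem~5.1]{EH}).
\\[.2cm]
Their central construction applies to a fiber functor $\rho$ over any $k$-scheme $S$. It yields a pro-finite principal bundle $X_\rho\to S\times_kX$, the universal covering, with projections
\begin{equation}\label{1.2}
S\xleftarrow{\ p_\rho\ }X_\rho\xrightarrow{\ \pi_\rho\ }X
\end{equation}
(\cite[Theorem~2.7]{EH}, and \cite[Proposition~2.14]{EH} for $\sC^N(X)$ over a perfect field). A section of $p_\rho$ consists of a point $x\in X(S)$ and of an isomorphism between $\rho$ and $\rho_x:V\mapsto x^*V$. The construction itself provides no such section. In \cite[Remarks~5.8, 2)]{EH} they ask for assumptions on $X$ and $k$ under which a fiber functor over $S$ forces the existence of an $S$-point.
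\\[.2cm]
Borne and Vistoli \cite{BV} showed that $\sC^N(X)$ is a Tannaka category over any field, and used its gerbe to formulate a section conjecture in all characteristics (\cite[Section~9]{BV}). Over finite extensions of $\Q_p$, Bresciani \cite{Bre} proved the variant of the conjecture for the toric fundamental group, and a proof for the \'etale fundamental group is announced in \cite{OA}. Over global fields of characteristic $p$, Poonen and Voloch \cite{PV}, then Creutz and Voloch \cite{CV}, showed that the Brauer--Manin obstruction cuts out the rational points of a non-isotrivial curve among its adelic points. There, local points are given from the start, whereas a fiber functor comes with no point at all.
\\[.2cm]
In this article we show that in characteristic $p$ the covering \eqref{1.2} does produce the point. {F}rom now on, $k$ has characteristic $p>0$. We call $X$ {\it isotrivial} if $X_{\bar k}$ descends to the algebraic closure of the perfect field $\bigcap_nk^{p^n}$. For $k$ of finite type over $\F_p$ this is the usual notion. The arithmetic assumption is the following.
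\begin{itemize}
\item[(B)] For every finite extension $\ell\supset k$ and every $t\in\ell\setminus\ell^p$, there is a finite extension $\ell'\supset\ell$ such that $\Br(\ell')\to\Br(\ell'(t^{1/p}))$ is not injective.
\end{itemize}

\begin{thm}[See Theorem \ref{thm4.2}]\label{thm1.1}
Assume that $k$ fulfills {\rm (B)} and that $X$ is not isotrivial. Let $S$ be a reduced $k$-scheme of finite type, and let $\rho$ be a fiber functor on $\sC^N(X)$ over $S$. Then $p_\rho$ has exactly one section. In other words, $\rho$ is isomorphic to $\rho_x$ for a unique $x\in X(S)$, by a unique isomorphism.
\end{thm}
\noindent
Condition (B) holds for fields of finite type over $\F_p$, for the fields $\F_q((t_1))\cdots((t_d))$, for function fields in at least two variables over any field, and for function fields and Laurent series fields over any imperfect field. So the case $S=\Spec k$ proves the section conjecture for Nori's gerbe, for non-isotrivial curves over all these fields (Corollary \ref{cor6.3}). This is the conclusion of \cite[Theorem~5.1]{EH}, now in characteristic $p$ and with no conjecture assumed.
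\\[.2cm]
One cannot allow nilpotents in $S$ (Proposition \ref{prop5.5}). For a large class of fields, the assumptions on $X$ and $k$ cannot be weakened either.

\begin{thm}[See Theorem \ref{thm6.2}]\label{thm1.2}
Assume that $[k:k^p]\le p$, or that $k$ is the field of fractions of an excellent domain which is not a field. Then the following are equivalent.
\begin{itemize}
\item[1)] $X$ is not isotrivial, and $\Br(\ell)[p]\ne0$ for some finite extension $\ell\supset k$.
\item[2)] For every reduced $k$-scheme $S$ of finite type and every fiber functor $\rho$ on $\sC^N(X)$ over $S$, the morphism $p_\rho$ has exactly one section.
\item[3)] Every such $\rho$ is isomorphic to $\rho_x$ for some $x\in X(S)$.
\end{itemize}
\end{thm}
\noindent
Let us explain the mechanism for $k=\F_p(t)$ and $S=\Spec k$. The scheme $X_\rho$ is a limit of finite torsors $Y\to X$. As $X$ is not isotrivial, $Y(k^s)$ is finite for $Y$ high enough in the tower. This kind of finiteness is known from the Mordell--Lang problem (\cite{BuV}, \cite{Hr}), and is also used in \cite{PV} and \cite{CV}. It forces $t$ to have a $p$-th root on the normalization $Y'$ of $Y_\red$, although $H^0(Y,\sO_Y)=k$. We use this root to glue bundles on $Y$ which are trivial on $Y'$. Such bundles are trivial on $X_\rho$. If $Y(k^s)$ is empty, one of them splits a given class of order $p$ in $\Br(k)$, which is absurd. If $Y(k^s)$ has two points, another one prevents them from both lifting to $X_\rho$. So $X_\rho(k^s)$ is a single point, which is then rational.
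\\[.2cm]
The search for points in the tower of a section goes back to Tamagawa \cite{Ta}. That a section kills the Brauer obstruction of torsion line bundles is an idea of Stix \cite{St}. What we add is to exploit it on the non-reduced curves of Nori's tower, by gluing. This is done in section 3. In section 4 we reach general $k$ and $S$ by extracting $p$-power roots in all directions but a generic one. Section 5 contains the counterexamples.
\\[.2cm]
The method needs an imperfect field. It says nothing on Grothendieck's conjecture over number fields. Nor do we know whether (B) is necessary for the fields not covered by Theorem \ref{thm1.2}.

\section{Essentially finite bundles}

\begin{notas}\label{nota2.1}
The field $k$ has characteristic $p>0$, and $X$ is a smooth projective geometrically connected curve of genus $\ge2$ over $k$, with Jacobian $J$. A {\it finite cover} is a finite surjective morphism. Torsors are taken in the flat topology. We denote by $\sC^N(X)$ the full category of essentially finite bundles (\cite{No}, \cite[Definition~7.7]{BV}). A {\it fiber functor over} $S$ is an exact $k$-linear tensor functor from $\sC^N(X)$ to vector bundles on $S$. A point $x\in X(S)$ defines the fiber functor $\rho_x=x^*$. The identity of $X$ defines the tautological one $\tau$.
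\end{notas}

\noindent We quote the following results.

\begin{eig}\label{eig2.2}
\begin{itemize}
\item[1)] There is a morphism from $X$ to a pro-finite gerbe $\Pi_X$ over $k$ such that pull-back is an equivalence $\Rep(\Pi_X)\cong\sC^N(X)$ (\cite[Theorem~7.9]{BV}). So fiber functors over $S$ are the objects of $\Pi_X(S)$ (\cite{De}), and the Tannaka sub-category $\langle V\rangle$ spanned by an object $V$ corresponds to a finite gerbe $\Gamma_V$.
\item[2)] A bundle on $X$ lies in $\sC^N(X)$ if and only if it is trivialized by a finite cover (\cite{BdS} for $k=\bar k$, \cite[Theorem~I]{TZ} in general).
\item[3)] Let $x\in X(k)$, and embed $X$ in $J$ by means of $x$. The pull-back to $X$ of $n:J\to J$ defines a surjection from $\pi^N(X,x)={\rm Aut}^\otimes(\rho_x)$ onto $J[n]$, for all $n\ge1$ (see \cite{An}).
\end{itemize}
\end{eig}

\noindent The next lemma is a variant of a result in \cite{ABETZ}.

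\begin{lem}\label{lem2.3}
Let $f:Y\to X$ be a torsor under a finite $k$-group scheme, or the projection $X_\ell\to X$ for a finite extension $\ell\supset k$. If a bundle $M$ on $Y$ is trivialized by a finite cover of $Y$, then $f_*M$ lies in $\sC^N(X)$.
\end{lem}
\begin{proof}
In both cases there are a finite $k$-scheme $T$ and a finite cover $Z\to X$ with $Y\times_XZ\cong T\times_kZ$. We may assume that $Z$ is integral and is a scheme over a finite extension $k'$ of $k$ such that all points of $T_{k'}$ are rational. A composition series of $\sO(T_{k'})$ filters $(f_*M)|_Z$, with graded pieces of the shape $g^*M$ for morphisms $g:Z\to Y$. After replacing $Z$ by a finite cover, these pieces are trivial.
\\[.2cm]
It remains to see that any $e\in H^1(Z,\sO_Z)$ dies on a finite cover. The Frobenius iterates of $e$ are linearly dependent over $k$, so $P(e)=0$ for a monic additive polynomial $P$. Hence $e$ comes from a torsor under the finite kernel of $P:\G_a\to\G_a$, and dies on this torsor. We conclude by Properties \ref{eig2.2}, 2).
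\end{proof}

\begin{cor}\label{cor2.4}
For any algebraic extension $\ell\supset k$ one has $\Pi_{X_\ell}=\Pi_X\times_k\ell$.
\end{cor}
\begin{proof}
Let $\ell$ be finite over $k$. Then $\Rep(\Pi_X\times_k\ell)$ is the category of objects of $\sC^N(X)$ with an action of $\ell$, so it embeds fully in $\sC^N(X_\ell)$. By Lemma \ref{lem2.3} the embedding is essentially surjective. In general one passes to the limit over the finite sub-extensions.
\end{proof}

\noindent We now recall the construction of \cite{EH}, in a form valid over any field.

\begin{defn}\label{defn2.5}
Let $\rho$ be a fiber functor over $S$. Its {\it universal covering} is
$$X_\rho=S\times_{\Pi_X}X=\varprojlim_VY_V,\qquad Y_V=S\times_{\Gamma_V}X,$$
where $V$ runs over the objects of $\sC^N(X)$, ordered by inclusion of the categories $\langle V\rangle$. A {\it lift} of $z\in S(T)$ is a point of $X_\rho(T)$ above $z$, that is a point $x\in X(T)$ together with a tensor isomorphism $z^*\rho\cong\rho_x$. We write $Y_{V,z}=Y_V\times_ST$. Its $T$-points are described in the same way, with an isomorphism given on $\langle V\rangle$ only.
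\end{defn}

\begin{eig}\label{eig2.6}
\begin{itemize}
\item[1)] The morphism $Y_V\to S\times_kX$ is finite and flat, and all its geometric fibers have the same number of points. Indeed it is a base change of the diagonal of the finite gerbe $\Gamma_V$.
\item[2)] The formation of $X_\rho$ commutes with base change in $S$. If $S$ is a scheme over an algebraic extension $\ell$ of $k$, then $X_\rho$ is also the universal covering of a fiber functor on $\sC^N(X_\ell)$, by Corollary \ref{cor2.4}.
\item[3)] Let $S=\Spec k$. Then $Y_V\to X$ is a torsor under the Tannaka group $G_V$ of $\langle V\rangle$. Its structure sheaf corresponds to the regular representation, so $H^0(Y_V,\sO)=k[G_V]^{G_V}=k$. Hence $H^0(X_\rho,\sO)=k$. By definition, $\pi_\rho^*W$ is trivial for all $W$ in $\sC^N(X)$.
\end{itemize}
\end{eig}

\begin{prop}\label{prop2.7}
Let $\rho$ be a neutral fiber functor, and let $u:X_\rho\to Y=Y_V$ be the projection. If a bundle $M$ on $Y$ is trivialized by a finite cover, then $u^*M$ is trivial.
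\end{prop}
\begin{proof}
Let $f:Y\to X$ be the projection. The map $u$ corresponds to a homomorphism of algebras $u^\sharp:\pi_\rho^*f_*\sO_Y\to\sO_{X_\rho}$, and $u^*M$ is the cokernel of
$$\pi_\rho^*f_*\sO_Y\otimes\pi_\rho^*f_*M\to\pi_\rho^*f_*M,\qquad a\otimes m\mapsto am-u^\sharp(a)m.$$
Both bundles are trivial by Lemma \ref{lem2.3}. As $H^0(X_\rho,\sO)=k$, the map is given by a constant matrix.
\end{proof}

\begin{prop}\label{prop2.8}
Let $k=\bar k$, and let $\rho$ be a neutral fiber functor. Two points of $X_\rho$ with values in the dual numbers $k[\varepsilon]$ which agree modulo $\varepsilon$ are equal.
\end{prop}
\begin{proof}
We write $\Fr$ for absolute Frobenius maps. Embed $X$ in $J$, and let $q:\tilde X\to X$ be the pull-back of $\Fr:J\to J$. For the $k$-structure induced by $q$, it is a torsor under a finite group scheme. There is a nilpotent immersion $i:X\to\tilde X$ with $q\circ i=\Fr$. As $\tilde X$ has dimension one, any $V$ in $\sC^N(X)$ extends to a bundle $\tilde V$ on $\tilde X$. By Lemma \ref{lem2.3}, $W=q_*\tilde V$ lies in $\sC^N(X)$. Adjunction yields a surjection
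$$e_V:\Fr^*W=i^*q^*q_*\tilde V\to V$$
in $\sC^N(X)$.
\\[.2cm]
The two given points yield $x_1,x_2\in X(k[\varepsilon])$, equal modulo $\varepsilon$, and a tensor isomorphism $\psi:\rho_{x_1}\to\rho_{x_2}$ which is the identity modulo $\varepsilon$. The Frobenius map of $k[\varepsilon]$ kills $\varepsilon$. So $\Fr\circ x_1=\Fr\circ x_2=:y$, and $\Fr^*(\psi_W)$ is the identity of $y^*W$. Moreover $\psi_{\Fr^*W}=\Fr^*(\psi_W)$, since $\Fr^*W$ is the sub-bundle of ${\rm Sym}^pW$ spanned by the $p$-th powers. Therefore
\begin{equation}\label{2.1}
x_2^*e_V=\psi_V\circ x_1^*e_V\quad\text{on }y^*W.
\end{equation}
Take $V=\sO_X$ and $\tilde V=\sO_{\tilde X}$. Then $x_j^*e_V$ is the homomorphism of algebras which defines the point $i\circ x_j$ above $y$. So $x_1=x_2$. Now \eqref{2.1} and the surjectivity of $e_V$ show that $\psi_V$ is the identity for all $V$.
\end{proof}

\section{Points over separably closed fields}

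\begin{notas}\label{nota3.1}
In this section $F$ is a separably closed field with $[F:F^p]=p$, and $t\in F\setminus F^p$. By MacLane's criterion, a field $E\supset F$ is separable over $F$ if and only if $t\notin E^p$. Hence, for an integral $F$-scheme $Z$ of finite type,
\begin{equation}\label{3.1}
t\notin F(Z)^p\ \Longrightarrow\ Z(F)\text{ is dense in }Z.
\end{equation}
The curve $X$ defines a $k$-point of the coarse moduli scheme of curves over $\F_p$. We call {\it moduli of} $X$ the elements of $k$ in the image of the residue field of this point. The field $\bigcap_nk^{p^n}$ is algebraically closed in $k$. So $X$ is not isotrivial if and only if some modulus $j$ lies outside of $\bigcap_nk^{p^n}$. This property of $j$ persists in finite extensions of $k$, and therefore in finitely generated ones.
\end{notas}

\noindent The following lemma is essentially known (\cite{BuV}, \cite{Hr}). Since we need it for arbitrary $F$, we give a proof. It follows the jet argument of \cite{BuV} and uses Frobenius descent as in \cite{Sz}.

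\begin{lem}\label{lem3.2}
Let $k=F$, and let $X\subset J$ be non-isotrivial. There is an $n$ such that $X(F)\cap(a+p^nJ(F))$ is finite for all $a\in J(F)$.
\end{lem}
\begin{proof}
Let $\partial=d/dt$. For $W$ smooth over $F$, let $W^1\to W$ be the torsor under the tangent bundle whose local sections are the derivations of $\sO_W$ extending $\partial$. A point $x\in W(F)$ has the lift $\nabla x\in W^1(F)$ given by $f\mapsto\partial(f(x))$. These constructions are functorial and commute with products. So $J^1$ is a commutative extension of $J$ by a vector group, $\nabla$ is a homomorphism, and $X^1$ is closed in $J^1$. Multiplication by $p$ on $J^1$ factors through a homomorphism $\lambda:J\to J^1$, and $\nabla(pb)=\lambda(b)$ for $b\in J(F)$. Let $c\in H^1(X,T_X)$ be the class of $X^1$.
\\[.2cm]
Assume first $c\ne0$. We show that $n=1$ works. The scheme
$$Z=\{b\in J\ |\ \nabla a+\lambda(b)\in X^1\}$$
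is closed in the $J[p]$-torsor $\{b\in J\ |\ a+pb\in X\}$ over $X$, and contains all its $F$-points. If these are infinite in number, then $Z_{\bar F}$ contains an integral curve, and $c$ dies on its normalization. This normalization maps to $X_{\bar F}$ by a power of Frobenius followed by a connected \'etale covering $e:X'\to X_{\bar F}$. Now $e^*$ is injective on $H^1(T_X)$, because $T_X\otimes(e_*\sO/\sO)$ is a sum of negative line bundles on a finite cover and so has no sections. For a line bundle $N$ on $X'$ with $\deg N\le\deg T_{X'}$, the kernel of $H^1(N)\to H^1(N^p)$ is a quotient of
$$H^0(N\otimes(\Fr_*\sO/\sO))\subset H^0(N^p\otimes\Omega^1_{X'})=0.$$
Hence $c=0$, a contradiction.
\\[.2cm]
Assume now $c=0$. Then $\partial$ extends to a derivation $D$ of $\sO_X$, and $D^p\in H^0(X,T_X)=0$. As $Dt=1$, one has $\sO_X=\ker(D)\otimes_{F^p}F$. So $X=X_1^{(p)}$ for a curve $X_1$ over $F$, whose moduli are the $p$-th roots of those of $X$. This can be repeated only finitely many times. By induction we may assume that the lemma holds for $X_1$ with the integer $n-1\ge1$. The assertion does not depend on the base point, so we take $X\subset J$ to be the Frobenius twist of an embedding $X_1\subset J_1$. Let $\Phi:J_1\to J$ be the relative Frobenius map.
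\\[.2cm]
The descent to $F^p$ splits $J^1=J\times\Lie J$. The second component of $\nabla$ is a homomorphism $\delta:J(F)\to\Lie J$, and $\delta(x)\in T_xX$ for $x\in X(F)$. On $\Sigma=X(F)\cap(a+p^nJ(F))$ it has the constant value $\delta(a)$. If $\delta(a)\neq0$, then $\Sigma$ lies in a fiber of the canonical map of $X$, so is finite. If $\delta(a)=0$, then the points of $\Sigma$ are defined over $F^p$, that is $\Sigma=\Phi(\Sigma_1)$ with $\Sigma_1\subset X_1(F)$. The map $\Phi$ is injective on points, and $p^nJ(F)\subset\Phi(p^{n-1}J_1(F))$, since $p$ is the Verschiebung followed by $\Phi$. So $\Sigma_1$ lies in one class modulo $p^{n-1}J_1(F)$, and is finite.
\end{proof}

\begin{cor}\label{cor3.3}
Let $F\supset k$ be such that $X_F$ is not isotrivial. Let $\rho$ be a fiber functor over $S$, and let $z\in S(F)$. Then $Y_{V,z}(F)$ is finite for all large $V$.
\end{cor}
\begin{proof}
Take $n$ as in Lemma \ref{lem3.2} for $X_F$. Choose $\ell\subset F$ finite and separable over $k$ with $X(\ell)\neq\emptyset$, and let $T\to X_\ell\subset J_\ell$ be the pull-back of $p^n$. The direct image $V$ of $\sO_T$ on $X$ lies in $\sC^N(X)$ by Lemma \ref{lem2.3}. Its structure of $\ell$-algebra and the action of $J[p^n]$ are given by morphisms in $\langle V\rangle$. So if $x,x'\in X(F)$ are images of points of $Y_{V,z}(F)$, the $J[p^n]$-torsors $T_x$ and $T_{x'}$ over $F$ are isomorphic. This means $x-x'\in p^nJ(F)$. Hence $Y_{V,z}(F)$ is finite. The same holds beyond $V$, as the transition maps are finite.
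\end{proof}

\noindent We come to the two gluing constructions. Let $Y$ be a proper scheme of pure dimension one over a field. Let $Y'$ be the normalization of $Y_\red$, and let $C\subset Y_\red$ and $C'\subset Y'$ be the finite sub-schemes defined by the conductor. By \cite[\S2]{Mi}, bundles on $Y_\red$ are equivalent to triples consisting of a bundle on $Y'$, a bundle on $C$, and an isomorphism between their pull-backs to $C'$.

\begin{prop}\label{prop3.4}
Let $\rho$ be a neutral fiber functor, over an arbitrary $k$. Let $t\in k\setminus k^p$ be a $p$-th power in all residue fields of $Y=Y_V$. Then $\Br(k)\to\Br(k(t^{1/p}))$ is injective.
\end{prop}
\begin{proof}
Let $A$ be a central simple $k$-algebra of degree $m$, split by $k(t^{1/p})$. We construct a bundle $M$ of rank $m$ on $Y$ with $A\otimes_k\sO_Y\cong{\mathcal E}nd(M)$, which is trivial on $Y'$.
\\[.2cm]
By normality, $Y'$ is a scheme over $k(t^{1/p})$. This identifies $A\otimes\sO_{Y'}$ with the endomorphisms of the trivial bundle of rank $m$. The residue fields of the Artin scheme $C$ split $A$, so $A\otimes\sO_C$ is a matrix algebra as well. On the Artin scheme $C'$ the two identifications are conjugate, by the theorem of Skolem--Noether. Gluing by a conjugating matrix, we obtain $M$ on $Y_\red$, with its action of $A$.
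\\[.2cm]
We lift it to $Y$ along successive square-zero ideals $I$. Locally a lift exists, as matrix units lift. Two lifts are locally isomorphic, and the automorphisms of a lift form the sheaf $1+I$. So the obstruction lies in $H^2(Y,I)=0$.
\\[.2cm]
By Proposition \ref{prop2.7}, $M$ is trivial on $X_\rho$. Thus $A$ acts on $H^0(X_\rho,u^*M)\cong k^m$, and is split.
\end{proof}

\begin{prop}\label{prop3.5}
Let $k=F$, let $X$ be non-isotrivial, and let $\rho$ be a neutral fiber functor. Then $X_\rho(F)$ has at most one element.
\end{prop}
\begin{proof}
Assume that there are two. By Corollary \ref{cor3.3} we find $Y=Y_V$ such that $Y(F)$ is finite and their images $y_1,y_2\in Y(F)$ are distinct. By \eqref{3.1}, $t$ has a $p$-th root $t^{1/p}\in H^0(Y',\sO)$. As $t\notin F^p$, both $y_1$ and $y_2$ lie in $C$.
\\[.2cm]
Let $g\in\sO(C')^\times$ be equal to $t^{1/p}$ above $y_2$ and to $1$ elsewhere. It defines the line bundle
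$$L_0=\{(a,b)\in\sO_{Y'}\times\sO_C\ |\ a=gb\text{ on }C'\}$$
on $Y_\red$. Let $b_0\in\sO(C)^\times$ be equal to $t^{-1}$ at $y_2$ and to $1$ elsewhere. Then $g^pb_0=1$, so $\theta_0=(1,b_0)$ generates $L_0^p$. As $Y$ has dimension one, $L_0$ lifts to a line bundle $L$ on $Y$. Let $q$ be a power of $p$ such that $a^q=0$ for all nilpotent local sections $a$ of $\sO_Y$. The $q$-th powers of local lifts of $\theta_0$ glue to a generator $\theta$ of $L^{pq}$.
\\[.2cm]
For $y\in Y(F)$, write $\theta(y)=c\,e^{pq}$, where $e$ is a basis of $L|_y$. The class $c(y)$ of $c$ in $F^\times/(F^\times)^{pq}$ does not depend on $e$. By construction $c(y_1)=1$ and $c(y_2)=t^{-q}\ne1$. On the other hand, $u^*L$ has a generator $e$ by Proposition \ref{prop2.7}, and $u^*\theta=c\,e^{pq}$ with $c\in H^0(X_\rho,\sO)=F$. So $c(y)$ is constant on the image of $X_\rho(F)$, a contradiction.
\end{proof}

\begin{lem}\label{lem3.6}
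Let $R=\varinjlim R_i$ be a filtered limit of algebras over an $\F_p$-algebra $R_0$, let $Y$ be of finite presentation over $R_0$, and let $t\in R_0$. If $t$ is a $p$-th power in all residue fields of $Y_R$, then the same holds for some $Y_{R_i}$.
\end{lem}
\begin{proof}
We may assume that $Y$ is affine. The constructible sets $\{b\ne0,\ a^p=tb^p\}$, with $a,b\in\sO(Y_R)$, cover $Y_R$. Finitely many of them suffice, by compactness of the constructible topology. They are defined over some $R_i$, and they cover $Y_{R_i}$ for $i$ large (\cite[8.3]{EGA}).
\end{proof}

\begin{thm}\label{thm3.7}
Let $k$ fulfill {\rm (B)}, let $S$ be of finite type over $k$, and let $\rho$ be a fiber functor over $S$. Assume that $F$ is algebraic over $k$ and that $X_F$ is not isotrivial. Then every $z\in S(F)$ has exactly one lift.
\end{thm}
\begin{proof}
Uniqueness is Proposition \ref{prop3.5}, which applies by Properties \ref{eig2.6}, 2). By Corollary \ref{cor3.3} the set of lifts is a filtered inverse limit of finite sets $Y_{V,z}(F)$. So we have to show that none of them is empty.
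\\[.2cm]
Assume $Y_{V,z}(F)=\emptyset$. By \eqref{3.1}, $t$ is a $p$-th power in all residue fields of $Y_{V,z}$. The point $z$ comes from some $z_0\in S(\ell)$, with $\ell\subset F$ finite over $k$ and $t\in\ell$. By Lemma \ref{lem3.6}, after enlarging $\ell$ in $F$, the element $t$ is a $p$-th power in all residue fields of $Y_{V,z_0}$. This remains true over every finite extension $\ell'\supset\ell$. By Proposition \ref{prop3.4}, all maps $\Br(\ell')\to\Br(\ell'(t^{1/p}))$ are injective. As $t\notin\ell^p$, this contradicts (B).
\end{proof}

\section{Sections of the universal covering}
\noindent
In this section $k$ fulfills (B), $X$ is not isotrivial, $S$ is of finite type over $k$, and $\rho$ is a fiber functor over $S$. Corollary \ref{cor2.4} is not available for transcendental extensions. We reach those by specialization.
\\[.2cm]
Recall that $b_1,\ldots,b_m$ is a {\it $p$-basis} of an $\F_p$-algebra $R$ if $R$ is reduced and the monomials in the $b_i$ with exponents $<p$ form a basis of $R$ over $R^p$. Equivalently, the relative Frobenius map of $R$ over the polynomial ring $\F_p[b_1,\ldots,b_m]$ is an isomorphism. The bijectivity of the relative Frobenius map is stable under base change.

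\begin{prop}\label{prop4.1}
Let $K$ be a finitely generated field extension of $k$. Then every $z\in S(K)$ has exactly one lift.
\end{prop}
\begin{proof}
By Notations \ref{nota3.1} there is a modulus of $X$ of the shape $j=t^{p^r}$ with $t\in K\setminus K^p$. The curve $X$ remains non-isotrivial over every extension of $k(t)$ in which $t$ is not a $p$-th power.
\\[.2cm]
{\it Step 1: reduction to a finite $p$-basis.} Complete $t$ to a $p$-basis $t,(u_i)_{i\in\Lambda}$ of $K$, such that $u_i\in k$ for all $i$ outside of a finite set $I_0$. For $I\subset\Lambda$ finite and containing $I_0$, set
$$k_I=k(t)(u_i^{1/p^\infty},\ i\notin I),\qquad K_I=Kk_I.$$
Then $K_I$ is finitely generated over $k_I$ and has the finite $p$-basis $t,(u_i)_{i\in I}$. In particular $[k_I:k_I^p]$ is finite. All $K_I$ lie in $K_{I_0}$, and their intersection is $K$. So it is enough to show that $z$ has exactly one lift over each $K_I$.
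\\[.2cm]
We fix $I=\{1,\ldots,m\}$. The $du_i$ span $\Omega^1_{K_I/k_I}$, so we may assume that $u_1,\ldots,u_e$ is a transcendence basis of $K_I$ over $k_I$. We extend $z$ to a point of $S(R)$, where $R$ is a normal $k_I$-algebra of finite type with field of fractions $K_I$. As $R$ is finite over $R^p$, we may assume after localization that $t,u_1,\ldots,u_m$ is a $p$-basis of $R$.
\\[.2cm]
{\it Step 2: the generic direction.} Let $w_1,\ldots,w_m$ be variables. Set
$$R_1=R[w_1,\ldots,w_m],\qquad v_i=u_i+tw_i,\qquad R'=R_1[v_i^{1/p^\infty},w_i^{1/p^\infty};\ 1\le i\le m].$$
The ring $R_1$ has the $p$-basis $t,v_i,w_i$. So the field of fractions $E$ of $R'$ has the $p$-basis $t$. The ring $R'$ is normal, because the normal ring $R_1^{1/p^n}$ is free over $R_1[v_i^{1/p^n},w_i^{1/p^n}]$ for all $n$.
\\[.2cm]
Call a point of an $R'$-scheme {\it good} if its residue field is algebraic over $k$ and has the $p$-basis $t$. Theorem \ref{thm3.7} applies to the separable closure of such a residue field. We claim that the good points are dense in $\Spec R'$, which is homeomorphic to $\Spec R_1$.
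\\[.2cm]
The elements $w_1,\ldots,w_m,v_1,\ldots,v_e$ form a transcendence basis of $K_I(w)$ over $k_I$, and the points with coordinates in $\bar\F_p$ are dense in an affine space over $k_I$. So for any non-empty open subset of $\Spec R_1$, there is a maximal ideal $\mathfrak m$ of $\F_p[w_1,\ldots,w_m,v_1,\ldots,v_e]$ such that this subset contains an isolated point of $\Spec(R_1/\mathfrak mR_1)$. Its residue field $\kappa$ is finite over $k_I$. By base change, $R_1/\mathfrak mR_1$ has the $p$-basis $t,v_{e+1},\ldots,v_m$. Hence so has its direct factor $\kappa$. The corresponding point of $\Spec R'$ has residue field $\kappa(v_{e+1}^{1/p^\infty},\ldots,v_m^{1/p^\infty})$, and is good.
\\[.2cm]
The separable closure $E^s$ is the filtered union of its \'etale $R'$-sub-algebras $Q$. As \'etale maps are open, each $\Spec Q$ has a good point.
\\[.2cm]
{\it Step 3: $z$ has a lift over $E^s$.} By Corollary \ref{cor3.3} it is enough to show $Y_{V,z}(E^s)\ne\emptyset$ for all $V$. Otherwise, by \eqref{3.1} and Lemma \ref{lem3.6}, $t$ is a $p$-th power in all residue fields of $Y_V\times_S\Spec Q$ for some $Q$. Then the fiber above a good point of $\Spec Q$ has no separable point. This contradicts Theorem \ref{thm3.7}.
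\\[.2cm]
{\it Step 4: the lift over $E^s$ is unique.} Let $y_1\ne y_2$ be two lifts. Choose $V$ such that their images in $Y_V$ differ, and then $Q$ such that these images extend to disjoint sections of $Y_V\times_S\Spec Q$. Let $x_1,x_2\in X(Q)$ be the underlying points. Let $Q'\subset E^s$ be a strict henselization of $Q$ at a good point. It is a normal domain.
\\[.2cm]
We claim that $y_i\in X_\rho(Q')$. For any $W$, let $T\to\Spec Q'$ be the pull-back of $Y_W\to S\times_kX$ by $(z,x_i)$. It is a disjoint union of finite flat local schemes, one for each geometric point of the closed fiber. By Properties \ref{eig2.6}, 1), the generic fiber of each of them has exactly one geometric point. So the point of $T(E^s)$ defined by $y_i$ is invariant under the Galois group of $E^s$ over the field of fractions of $Q'$. By normality it lies in $T(Q')$. This proves the claim.
\\[.2cm]
Reducing $y_1$ and $y_2$ modulo the maximal ideal of $Q'$, we obtain two distinct lifts over the residue field. This again contradicts Theorem \ref{thm3.7}.
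\\[.2cm]
{\it Step 5: descent to $K_I$.} The unique lift $y$ over $E^s$ is Galois invariant, so is defined over $E$. Its image in $X(E)$ is defined over $K_I^{1/p^n}(w_1^{1/p^n},\ldots,w_m^{1/p^n})$ for some $n$. A rational map from an affine space to a curve of positive genus is constant. So this image, and therefore $y$ itself, is algebraic over $K_I$.
\\[.2cm]
It remains to see that $K_I$ is algebraically closed in $E$. Since $E$ is purely inseparable over $K_I(w)$, we have to show that an element $b\in K_I\cap E^p$ lies in $K_I^p$. The derivation $D$ of $E$ with $Dt=1$ kills $b$, $v_i$ and $w_i$. Thus $Du_i=-w_i$, and
$$0=Db=\frac{\partial b}{\partial t}-\sum_iw_i\frac{\partial b}{\partial u_i},$$
where the partial derivatives are taken in $K_I$. The $w_i$ are algebraically independent over $K_I$. So all partial derivatives of $b$ vanish, and $b\in K_I^p$.
\end{proof}

\begin{thm}\label{thm4.2}
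Let $k$ fulfill {\rm (B)}, let $X$ be non-isotrivial, and let $S$ be a reduced $k$-scheme of finite type. Then for every fiber functor $\rho$ over $S$, the morphism $p_\rho:X_\rho\to S$ has exactly one section.
\end{thm}
\begin{proof}
As $S$ is reduced and $p_\rho$ is separated, a section is determined by its values at the generic points. So uniqueness follows from Proposition \ref{prop4.1}.
\\[.2cm]
Let $Z\subset X_\rho$ be the reduced closure of the lifts of the generic points of $S$, and let $Z_0\subset S\times_kX$ be its reduced image. The morphism $Z\to Z_0$ is integral and birational. As the normalization of $Z_0$ is finite, so is $Z\to Z_0$. Thus $Z\to S$ is proper and surjective.
\\[.2cm]
Let $z\in S$ be a closed point. A closed point of the fiber $Z_z$ is a lift of $z$ over a finite extension of $\kappa(z)$. By Proposition \ref{prop4.1}, applied to $\kappa(z)$ and to this extension, it is the unique $\kappa(z)$-rational lift. So $Z_z$ is a local Artin scheme with residue field $\kappa(z)$. Its tangent space vanishes, by Proposition \ref{prop2.8} applied over $\bar k$. Hence $Z_z=\Spec\kappa(z)$. It follows that $Z\to S$ is finite, and by Nakayama's lemma that it is a closed immersion. Being surjective onto a reduced scheme, it is an isomorphism.
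\end{proof}

\section{Exotic fiber functors}
\noindent
As in \cite[Section~5]{EH}, we call a fiber functor over $S$ {\it exotic} if it is not isomorphic to any $\rho_x$, $x\in X(S)$. We construct such functors when $X$ is isotrivial, when the Brauer groups have no $p$-torsion, and when $S$ has nilpotents.

\begin{prop}\label{prop5.1}
If $X$ is isotrivial, there is an exotic fiber functor over $S=X_\ell$ for some finite extension $\ell\supset k$.
\end{prop}
\begin{proof}
By Corollary \ref{cor2.4} we may replace $k$ by a finite extension, and assume that $X$ is defined over a perfect subfield. Then $X=X_n^{(p^n)}$ for a compatible system of curves $X_n$, with relative Frobenius maps $\Phi_n:X_n\to X$. Let $\sC^\et(X)\subset\sC^N(X)$ consist of the objects $V$ for which $\Gamma_V$ is \'etale. As $\Phi_n$ is a universal homeomorphism, $\Phi_n^*:\sC^\et(X)\to\sC^\et(X_n)$ is an equivalence.
\\[.2cm]
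Over $\bar k$, any $V$ in $\sC^N(X)$ is trivialized by a finite torsor, hence by a power of Frobenius followed by an \'etale covering. So $\Phi_n^*V$ lies in $\sC^\et(X_n)$ for $n$ large. The rule $\Phi_n^*r(V)=\Phi_n^*V$ defines an exact tensor functor $r:\sC^N(X)\to\sC^\et(X)$, which is the identity on $\sC^\et(X)$.
\\[.2cm]
Assume that $\tau\circ r\cong\rho_f$ for some $f:X\to X$. Then $f^*$ fixes all line bundles on $X_{\bar k}$ of finite order prime to $p$. So it is the identity of $J$, and $f$ is an automorphism. Since $f^*V\cong r(V)$, we obtain $\sC^N(X)=\sC^\et(X)$. This contradicts Properties \ref{eig2.2}, 3) over $\bar k$, as $J[p]$ is not \'etale.
\end{proof}

\begin{lem}\label{lem5.2}
Assume that $[k:k^p]=p$ and that $\Br(\ell)[p]=0$ for all finite $\ell\supset k$. Then every finite gerbe $\Gamma$ over $k$ with connected automorphism groups has a $k$-point.
\end{lem}
\begin{proof}
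Dividing the automorphism groups by their Frobenius kernels defines a quotient gerbe of $\Gamma$. By induction on the order it has a $k$-point, and we replace $\Gamma$ by the fiber above this point. So we may assume that the automorphism groups are killed by Frobenius.
\\[.2cm]
Write $k'=k^{1/p}=k(\beta)$ with $\beta^p\in k$. The gerbe $\Gamma$ is smooth, so it has a point $\omega_0$ over $k^s$. Two such points become isomorphic over $(k^s)^{1/p}=k^s\otimes_kk'$, by a unique isomorphism. So $\omega_0\otimes_kk'$ descends to a fiber functor $\omega$ from $\Rep(\Gamma)$ to $k'$-vector spaces.
\\[.2cm]
Let $\vartheta$ be the $k$-derivation of $k'$ with $\vartheta\beta=\beta$. Consider the $k$-linear natural endomorphisms $D$ of $\omega$ with
$$D(av)=\vartheta(a)v+aDv\quad(a\in k'),\qquad D(v\otimes v')=Dv\otimes v'+v\otimes Dv'.$$
These are affine linear equations in the finite dimensional $k$-algebra ${\rm End}_k(\omega)$. Over $k^s$ they have the solution $1\otimes\vartheta$. So they have a solution $D$ over $k$. Since $\vartheta^p=\vartheta$, the $D^{p^n}$ are solutions as well, and we may assume that $D$ is diagonalizable over $k^s$.
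\\[.2cm]
The eigenvalues of $D$ form a finite Galois stable additive subgroup $M\subset k^s$, which contains $1$. Let $T$ be the $k$-group of multiplicative type with character group $M$. The character $1$ defines a surjection $T\to\mu_p$, with kernel $T_0$. The eigenspace decomposition makes $T$ act on $\omega$, compatibly with tensor products and with the action of $\mu_p$ on the torsor $\Spec k'$. In other words, $\omega$ descends to a morphism $[\Spec k'/T]\to\Gamma$.
\\[.2cm]
The source has a $k$-point if the $\mu_p$-torsor $\Spec k'$ lifts to a $T$-torsor. The obstruction lies in $H^2(k,T_0)$. Over a separable extension $\ell$ of degree prime to $p$, the group $T_0$ is a successive extension of copies of $\mu_p$, and $H^2(\ell,\mu_p)=\Br(\ell)[p]=0$. Hence $H^2(k,T_0)=0$.
\end{proof}

\begin{lem}\label{lem5.3}
Let $G\to H$ be a surjection from a pro-finite $k$-group scheme onto a finite one.
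\begin{itemize}
\item[1)] If $k$ is as in Lemma \ref{lem5.2} and $G$ is connected, every $H$-torsor over $k$ lifts to a $G$-torsor.
\item[2)] For any $k$, an $H$-torsor over $k[\varepsilon]$ with a trivialization modulo $\varepsilon$ lifts to a $G$-torsor with a trivialization modulo $\varepsilon$.
\end{itemize}
\end{lem}
\begin{proof}
We well-order the normal subgroups $U$ with $G/U$ finite, and lift by transfinite induction, taking inverse limits at the limit steps. At the other steps we have to pass from a quotient $G/N$ to
$$G/(N\cap U)=G/N\times_{G/NU}G/U.$$
So we have to lift a torsor along the surjection $G/U\to G/NU$ of finite group schemes. The lifts form a gerbe with finite flat automorphism groups. In case 1) it has a $k$-point by Lemma \ref{lem5.2}. In case 2) it is smooth over $k[\varepsilon]$, so the $k$-point given by the trivialization extends.
\end{proof}

\begin{prop}\label{prop5.4}
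If $k$ is as in Lemma \ref{lem5.2} and $X$ is not isotrivial, there is an exotic fiber functor over a finite separable extension of $k$.
\end{prop}
\begin{proof}
We allow finite separable extensions of $k$ throughout. Let $x\in X(k)$, $\rho=\rho_x$ and $G=\pi^N(X,x)$. By Corollary \ref{cor3.3} there is a $V$ with $Y_V(k^s)$ finite. Let $N$ be the kernel of $G\to G_V$. Then $H^1(k,N)$ classifies the neutral fiber functors endowed with an isomorphism with $\rho$ on $\langle V\rangle$. If none of them is exotic, then $Y_V(k)\to H^1(k,N)$ is surjective. So it is enough to show that $H^1(k,N)$ is infinite.
\\[.2cm]
By Properties \ref{eig2.2}, 3), the identity component $G^0$ is not finite. So $N$ has a finite quotient $H$ with $H^0\neq1$. A non-zero element of $\Lie H$ is either $p$-nilpotent, or has a non-zero semi-simple $p$-power. Hence, after a finite separable extension, $H^0$ contains a subgroup $H_1$ isomorphic to $\alpha_p$ or to $\mu_p$. The set $H^1(k,H_1)$, which is $k/k^p$ or $k^\times/(k^\times)^p$, is infinite. The map $H^1(k,H_1)\to H^1(k,H)$ has finite fibers, since the reductions to $H_1$ of an $H$-torsor $P$ are the $k$-points of the finite scheme $P/H_1$. By Lemma \ref{lem5.3}, 1) applied to $N^0\to H^0$, all classes in the image lift to $H^1(k,N)$.
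\end{proof}

\begin{prop}\label{prop5.5}
Let $k$ and $X$ be as in Theorem \ref{thm4.2}, and let $x\in X(k)$. Then there is an exotic fiber functor over $k[\varepsilon]$.
\end{prop}
\begin{proof}
Embed $X$ in $J$ by means of $x$, and choose $b\in\Lie J\subset J(k[\varepsilon])$ outside of $T_xX$. The fiber of $p:J\to J$ above $b$ is a $J[p]$-torsor, trivialized modulo $\varepsilon$. By Lemma \ref{lem5.3}, 2) it lifts to a $\pi^N(X,x)$-torsor, that is to a fiber functor $\rho$ over $k[\varepsilon]$, which reduces to $\rho_x$. If $\rho\cong\rho_{x'}$, then $x'$ reduces to $x$ by Theorem \ref{thm4.2}. So $x'\in T_xX$, and $x'-b$ lies in $\Lie J\cap pJ(k[\varepsilon])=0$. This contradicts the choice of $b$.
\end{proof}

\section{Applications}
\noindent
We first verify (B). For a field $\ell$, we denote by $[a,t)$ the cyclic algebra defined by $t\in\ell^\times$ and by the equation $y^p-y=a$. It is split by $t^{1/p}$, and every Brauer class split by $t^{1/p}$ has this shape. It is trivial if and only if $t$ is a norm from $\ell[y]/(y^p-y-a)$ (see \cite[4.7 and Chapter~9]{GS}).

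\begin{prop}\label{prop6.1}
The field $k$ fulfills {\rm (B)} in each of the following cases.
\begin{itemize}
\item[1)] $[k:k^p]=p$, and $\Br(\ell_0)[p]\neq0$ for some finite extension $\ell_0\supset k$.
\item[2)] $[k:k^p]>p$, and $k$ is the field of fractions of an excellent domain which is not a field.
\end{itemize}
\end{prop}
\begin{proof}
Let $\ell\supset k$ be finite, and let $t\in\ell\setminus\ell^p$.
\\[.2cm]
We prove 1). For fields with a $p$-basis of one element, a finite extension is isomorphic, by a power of Frobenius, to its maximal separable sub-extension. So we may assume that $\ell_0$ is separable over $k$. Then $\ell'=\ell\ell_0$ is separable over $\ell$. Thus $\ell'(t^{1/p})=(\ell')^{1/p}$, and the kernel in (B) is $\Br(\ell')[p]$. Moreover $\ell'$ is isomorphic to a finite separable extension $\ell_1$ of $\ell_0$. Let $[a,t_0)\ne0$ in $\Br(\ell_0)$, and write $a={\rm Tr}_{\ell_1/\ell_0}(a_1)$. Then $[a_1,t_0)\in\Br(\ell_1)[p]$ has corestriction $[a,t_0)$, so is not zero.
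\\[.2cm]
We prove 2). Normalizing and localizing, we see that $k$ is the field of fractions of an excellent discrete valuation ring. The completion $\hat k$ is separable over $k$, so $[\hat k:\hat k^p]>p$, and the residue field is imperfect. Hence $\ell$ too has an excellent discrete valuation ring with imperfect residue field $\kappa$. Let $\varpi$ be a uniformizer. By excellence, the ramification index and the residue degree of $\ell(t^{1/p})$ over $\ell$ have product $p$. Without changing this extension, we may therefore assume that $t$ is either a uniformizer, or a unit whose residue class is not in $\kappa^p$.
\\[.2cm]
If $t$ is a uniformizer, take $a=b\varpi^{-p}$, where $b$ is a unit whose residue class is not in $\kappa^p$. The extension $y^p-y=a$ has residue degree $p$, so norms have valuation divisible by $p$. If $t$ is a unit, take $a=\varpi^{-1}$. The extension is totally ramified, so the units which are norms have their residue class in $\kappa^p$. In both cases $t$ is not a norm, and $[a,t)\ne0$.
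\end{proof}

\begin{thm}\label{thm6.2}
Assume that $[k:k^p]\le p$, or that $k$ is the field of fractions of an excellent domain which is not a field. Then the conditions {\rm 1), 2), 3)} of Theorem \ref{thm1.2} are equivalent.
\end{thm}
\begin{proof}
If $X$ is not isotrivial, then $k$ is imperfect. So 1) implies 2) by Proposition \ref{prop6.1} and Theorem \ref{thm4.2}. By Definition \ref{defn2.5}, 2) implies 3).
\\[.2cm]
Assume 3). By Proposition \ref{prop5.1}, $X$ is not isotrivial. If $[k:k^p]>p$, then $k$ fulfills (B) by Proposition \ref{prop6.1}, 2), so some $\Br(\ell)[p]$ is not zero. If $[k:k^p]=p$, the same conclusion follows from Proposition \ref{prop5.4}.
\end{proof}

\noindent We finally return to \eqref{1.1}. Its splittings up to conjugation correspond to the neutral fiber functors on $\sC^\et(X)$ (\cite[Proposition~9.3]{BV}, which extends \cite[Corollary~4.6]{EH}).

\begin{cor}\label{cor6.3}
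Let $X$ be non-isotrivial, and let $k$ be one of the following fields of characteristic $p$:
\begin{itemize}
\item[-] a field of finite type over $\F_p$, or a local field;
\item[-] a function field in at least two variables over an arbitrary field;
\item[-] a function field in one variable, or a Laurent series field, over an imperfect field.
\end{itemize}
Then $x\mapsto\rho_x$ is a bijection from $X(k)$ to the set of isomorphism classes of neutral fiber functors on $\sC^N(X)$. A splitting of $\epsilon$ comes from a rational point if and only if its fiber functor extends from $\sC^\et(X)$ to $\sC^N(X)$. A reduced $k$-scheme $S$ of finite type carries a fiber functor on $\sC^N(X)$ if and only if $X(S)\ne\emptyset$.
\end{cor}
\begin{proof}
The field $k$ is not finite, since $X$ is not isotrivial. If it is global or local, then $[k:k^p]=p$, and $\Br(k)[p]\ne0$ by class field theory. All other fields in the list fall under Proposition \ref{prop6.1}, 2). So $k$ fulfills (B), and Theorem \ref{thm4.2} applies.
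\end{proof}

\end{document}
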